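\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BC{\mathbb C}
\def\D{\Delta}
\def\La{\Lambda}
\def\l{\lambda}
\def\ga{\gamma}
\def\e{\varepsilon}
\def\hb{\hbar}
\def\pt{\partial}
\def\cS{\mathcal S}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cO{\mathcal O}
\def\cC{\mathcal C}
\def\fA{\mathfrak A}
\def\se{\mathsf e}
\def\sk{\mathsf k}
\def\SL{\mathrm{SL}}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}
\def\vol{\operatorname{vol}}
\def\Vol{\operatorname{Vol}}

\begin{document}

\title{Nonabelian characters persist in the loop expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The terms of the loop expansion of the colored Jones function are rational
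functions with poles at the roots of the Alexander polynomial. We show that
these poles encode nonabelian $\SL_2(\BC)$ characters. For an arbitrary knot,
the classical limit of every recurrence of the colored Jones function vanishes
on every component of the character variety that passes through a root at
which the Alexander module is cyclic. This is one half of the AJ Conjecture
for such components. At a simple root we write down the equation of the
component in terms of the loop expansion. It follows that the colored Jones
function determines the hyperbolic volume, and so the knot up to finitely many
choices, among knots whose canonical component passes through a simple root.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History}

Let $J_N$ be the {\em colored Jones polynomial} of a $0$-framed knot $K$ in
$S^3$, colored by the $N$-dimensional module $V_N$ of
$U_q(\mathfrak{sl}_2)$. Its value on the unknot is
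$[N]=(q^N-q^{-N})/(q-q^{-1})$. Put $q=e^{\hb}$ and $m=q^N=e^y$. As a power
series in $y$ and $\hb$, the colored Jones function has the {\em loop
expansion}
\begin{equation}\label{eq.loop}
\frac{J_N}{[N]}=\sum_{k=0}^\infty \hb^k Q_k(m),\qquad
Q_0=\frac1{\D(m^2)},\qquad Q_k=\frac{P_k(m^2)}{\D(m^2)^{2k+1}},
\end{equation}
where $\D$ is the Alexander polynomial and the $P_k$ are Laurent polynomials.
The formula for $Q_0$ is the Melvin--Morton--Rozansky conjecture, proved by
Bar-Natan and Garoufalidis \cite{BG}. The formula for $Q_k$ is a theorem of
Rozansky \cite{Ro}, which Garoufalidis and Kricker lifted to the Kontsevich
integral \cite{GK}.

Although \eqref{eq.loop} is an expansion around abelian representations of the
knot group, it is not an abelian invariant. Garoufalidis showed that the
2-loop term survives Whitehead doubling, which destroys the Alexander module
\cite{Ga1}. One would like to know which nonabelian information the expansion
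holds.

The expected answer is the $\SL_2(\BC)$ character variety. The sequence $J_N$
satisfies a {\em recurrence} \cite{GL}: there is a nonzero
$P(q,m,l)=\sum_j p_j(q,m)\,l^j$ in $\BQ[q^{\pm1},m^{\pm1},l]$ with
$$
\sum_j p_j(q,q^N)\,J_{N+j}=0\qquad\text{for all large } N .
$$
The {\em AJ Conjecture} of Garoufalidis \cite{Ga2} (see also \cite{FGL,Gu})
says that for the minimal recurrence, $P(1,m,l)$ and the $A$-polynomial of
\cite{CCGLS} have the same irreducible factors, apart from those that do not
involve $l$. Here the $A$-polynomial includes the abelian factor $l-1$.

One half of this statement says that the factors of the $A$-polynomial do
occur. This half extracts geometry from the colored Jones function, and it
requires a lower bound on {\em all} recurrences. The published proofs treat
special families, such as two-bridge and pretzel knots. They bound the
recurrence from above using the skein module, and conclude with an
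irreducibility hypothesis \cite{Le,LT,LZ}. For general knots, Detcherry and
Garoufalidis prove this half for a particular recurrence attached to a diagram,
which is not known to be minimal \cite{DG}. Resurgence suggests that the
expansion around the abelian representations should know about the others
\cite{GMP,GGMW}. Our aim is to prove a general statement of this kind.

\subsection{Statement of the results}

Let $\pi$ be the group of $K$, let $\ell$ be the longitude, and let $\mu$ be
the meridian that has linking number $+1$ with $K$. Let $X_K$ be the variety of
pairs $(m,\chi)$, where $m\neq0,\pm1$ and $\chi$ is an $\SL_2(\BC)$ character of
$\pi$ with $\chi(\mu)=m+m^{-1}$. The eigenvalue $l$ of $\ell$ on the
$m$-eigenline of $\mu$ is a regular function on $X_K$. The $A$-polynomial
defines the one-dimensional part of the image of $(m,l)$.

The abelian characters $\chi_m$ form one component of $X_K$, on which $l=1$. Any
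other component can meet it only at a {\em root}, by which we mean a number
$m_0$ with $\D(m_0^2)=0$. Let $\fA$ be the Alexander module of $K$ over
$\BC[t^{\pm1}]$. We call the root {\em cyclic} if $\fA/(t-m_0^2)\fA$ is
one-dimensional, and {\em simple} if $m_0^2$ is a simple zero of $\D$. Simple
roots are cyclic, and so are all roots of a two-bridge knot.

\begin{theorem}\label{thm.1}
Let $K$ be a knot and $m_0$ a cyclic root. For every recurrence $P$ of $K$, the
function $P(1,m,l)$ vanishes on every irreducible component of $X_K$ that
contains $\chi_{m_0}$.
\end{theorem}

Nothing is assumed about hyperbolicity, about the skein module, or about the
dimension, smoothness or number of the components. Here is an application. The
case of prime determinant is due to L\^e and Zhang \cite{LZ}.

\begin{corollary}\label{cor.1}
The AJ Conjecture, as stated above, holds for every two-bridge knot whose
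determinant is a prime power.
\end{corollary}

At a simple root the component can be read off from the loop expansion. Put
$\pt=m\,d/dm$. Define rational functions $g_1,g_2,\dots$ of $m$ by the
triangular system
\begin{equation}\label{eq.g}
Q_{k-1}=\sum_{j=1}^{k} g_j\,\pt^jQ_{k-j}\qquad(k\ge1).
\end{equation}
It has a unique solution when $\D\ne1$, because then $\pt^kQ_0\neq0$.

\begin{theorem}\label{thm.2}
Let $m_0$ be a simple root. Then every $g_j$ is regular at $m_0$, and $g_1$ has
a simple zero there. The functions $(m,l)$ map the formal germ of $X_K$ at
$\chi_{m_0}$ isomorphically onto the germ at $(m_0,1)$ of the curve
$$
\sum_{j=1}^\infty g_j(m)\,(\log l)^j=0 .
$$
\end{theorem}

Thus the first $k$ corrections to the Alexander polynomial give the $k$-jet of
the nonabelian branch. For $k=1$, \eqref{eq.g} shows that the branch is
$$
\log\frac m{m_0}=-\frac{P_1(m^2)}{\big(\pt\,\D(m^2)\big)^2}\bigg|_{m=m_0}
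\log l+O\big((\log l)^2\big).
$$
For the right-handed trefoil, $\D=t-1+t^{-1}$ and
$P_1=2(t^2-2t+2-2t^{-1}+t^{-2})$. The slope is $-1/6$, in agreement with the
known equation $lm^6=-1$.

A {\em canonical component} of a hyperbolic knot is a component of $X_K$ that
contains the small deformations of a discrete faithful character. Let $\cC$ be
the class of hyperbolic knots that have a canonical component containing
$\chi_{m_0}$ for some simple root $m_0$. For example, a hyperbolic knot lies in
$\cC$ if it has a simple root and the nonabelian part of its character variety
is irreducible over $\BQ$.

\begin{corollary}\label{cor.2}
If $K\in\cC$ and $K'$ is any hyperbolic knot with the same colored Jones
function, then $\vol(K')\ge\vol(K)$. Hence, among the knots in $\cC$, the
colored Jones function determines the volume, and it determines the knot up to
finitely many choices. The same is true of the Kontsevich integral.
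\end{corollary}

These results say nothing about components that contain no reducible
character, or about roots that are not cyclic. In particular they do not apply
when $\D=1$, as for untwisted Whitehead doubles.

We use three known ideas. The loop expansion is a trace over Verma modules
\cite{Ro,HL}. The classical limit of the $R$-matrix is the Artin action on
holonomies \cite{KR}. Curves on the boundary torus act on $J_N$ by difference
operators \cite{FGL}. The new step is Proposition \ref{prop.ker}, which
identifies the kernel of the trace near a cyclic root. Its proof imitates the
Borel transform of an integral $\int_0e^{S(u)/\hb}\,b(u)\,du$, but it is purely
algebraic.

\section{Proofs}

\subsection{A trace on the Weyl algebra}

Write $K$ as the closure of a braid $\beta$ on $n$ strands, and let
$\cS=\BC[m^{\pm1/2}]$. For a commutative $\cS$-algebra $\La$, let $A^d(\La)$ be
the set of formal sums
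$$
\sum c_{r,a,b}\,\hb^r z^aw^b,\qquad c_{r,a,b}\in\La,\quad |a|-|b|=d,
$$
where $z=(z_1,\dots,z_n)$ and $w=(w_1,\dots,w_n)$. We call $d$ the {\em charge}.
With $[w_i,z_j]=\delta_{ij}\hb$ and all other commutators zero,
$A(\La)=\bigoplus_dA^d(\La)$ is an algebra. It is filtered by {\em degree},
where $\deg z_j=\deg w_j=1$ and $\deg\hb=2$, and each $A^d(\La)$ is complete.
The algebra $A(\cS)$ acts faithfully on polynomials in $z$ with coefficients in
$\cS[[\hb]]$, with $w_j=\hb\,\pt/\pt z_j$.

Polynomials in one variable $z$ form a Verma module. If $\nu=zw$, the action is
\begin{gather*}
F=z,\qquad \sk=mq^{-1}e^{-2\nu},\\
\se:=(q-q^{-1})^2E=w\,\frac{e^\nu-e^{-\nu}}{\nu}\,(me^{-\nu}-m^{-1}e^{\nu}),
\end{gather*}
where $\sk$ is the group-like generator. The coproduct is
$E\mapsto E\otimes\sk+1\otimes E$ and $F\mapsto F\otimes1+\sk^{-1}\otimes F$.
When $m=q^N$, the $z^i$ with $i\ge N$ span a submodule with quotient $V_N$.

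On two Verma modules, the $R$-matrix divided by the framing factor
$q^{(N^2-1)/2}$ is $D\Theta$, where
\begin{align*}
D(z_1^iz_2^j)&=(q/m)^{1+i+j}q^{2ij}\,z_1^iz_2^j,\\
\Theta^{\pm1}(z_1^iz_2^j)&=\sum_{k=0}^i(\pm1)^kq^{\pm k(k-1)/2}
\begin{bmatrix}i\\k\end{bmatrix}
\prod_{r=0}^{k-1}(mq^{r-i}-m^{-1}q^{i-r})\;z_1^{i-k}z_2^{j+k}.
\end{align*}
The usual formula for the logarithm of the $q$-exponential gives
$$
\Theta=e^{g/\hb},\qquad
g=\sum_{k\ge1}\frac{\hb\,(\se_1z_2)^k}{k(q^k-q^{-k})}\in A^0(\cS).
$$
Let $\hat\beta$ be the resulting operator of the braid, and put
$T=\sk_2\cdots\sk_n\hat\beta$.

\begin{lemma}\label{lem.auto}
The map $\phi(a)=T^{-1}aT$ is an automorphism of $A(\cS)$ that preserves the
charge and the degree filtration. The operator $H=\hb\,T^{-1}\pt T$ lies in
$A^0(\cS)$ and has degree at least $2$.
\end{lemma}

\begin{proof}
Both properties pass to products and inverses, and hold for permutations and
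for $\sk_j$. For $D$ we have $Dz_1D^{-1}=(q/m)z_1e^{2\nu_2}$, similar formulas
for the other generators, and $\hb D^{-1}\pt D=-\hb-\nu_1-\nu_2$.

For $\Theta$, the derivation $\delta=\hb^{-1}[g,\cdot\,]$ preserves $A(\cS)$ and
does not lower the degree. It raises the charge in the variables $z_2,w_2$ by at
least one. So for a monomial $a$, the element $\delta^k(a)$ has degree at least
$k-\deg a$. Hence $e^{\pm\delta}$ converges, and so does
$\hb\,\Theta^{-1}\pt\Theta=\sum_k(-\delta)^k(\pt g)/(k+1)!$.
\end{proof}

We will also insert curves. Below $\beta$, consider a slab in which $K$ consists
of $n$ vertical strands. The rest of $K$ is a trivial tangle, so every knot $C$
in the complement of $K$ can be isotoped into the slab. Color $C$ by $V_2$, in a
basis in which $E$ and $F$ act by $(q-q^{-1})^{-1}e_{12}$ and
$(q-q^{-1})e_{21}$. The two $R$-matrices between $V_2$ and the $j$th strand are
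\begin{equation}\label{eq.L}
L_j^+=\begin{pmatrix}\sk_j^{1/2}&0\\0&\sk_j^{-1/2}\end{pmatrix}
\begin{pmatrix}1&z_j\\0&1\end{pmatrix},\qquad
L_j^-=\begin{pmatrix}\sk_j^{1/2}&0\\0&\sk_j^{-1/2}\end{pmatrix}
\begin{pmatrix}1&0\\\se_j&1\end{pmatrix}.
\end{equation}
Self-crossings, cups and caps of $C$ have entries in $\BC[[\hb]]$ and reduce to
their classical values modulo $\hb$. So the slab defines an element
$O_C\in A^0(\cS)$.

Let $\Pi$ be the projection onto the monomials that do not involve $z_1$. Define
$$
\tau(a)=\Tr(\Pi\,T\,a),\qquad a\in A^0(\cS).
$$
For a generator $\xi\in\{z_j,w_j\}$ put $\xi^-=\xi$ and $\xi^+=\phi(\xi)$, with
the two exceptions $z_1^-=0$ and $w_1^+=0$. Extend this notation linearly to the
spans $Z$ of the $z_j$ and $W$ of the $w_j$. For $a$ of charge opposite to that
of $\xi$, put
\begin{equation}\label{eq.r}
r_\xi(a)=a\,\xi^--\xi^+a=(\xi^--\xi^+)\,a+[a,\xi^-].
\end{equation}
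Let $\cR(\La)\subset A^0(\La)$ be the set of sums $\sum_\xi r_\xi(a_\xi)$ over
the $2n$ generators.

\begin{lemma}\label{lem.trace}
The trace $\tau(a)$ converges in $\BC[[y,\hb]]$, and:
\begin{enumerate}
\item[(a)] $\tau(z^aw^b)$ is divisible by $\hb^{|b|}$;
\item[(b)] $\tau$ vanishes on $\cR(\cS)$;
\item[(c)] $\hb\,\pt\,\tau(a)=\tau(\nabla a)$, where $\nabla a=Ha+\hb\,\pt a$;
\item[(d)] at $y=N\hb$, the series $[N]\tau(1)$ and $[N]\tau(O_C)$ are the
invariants of $K$ and of $K\cup C$, with $K$ colored by $V_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace $\tau(z^aw^b)$ is a state sum over labelings of the edges of a long
knot diagram by exponents of $z$, with label $0$ at both ends. A crossing $c$
that transfers $k_c$ units contributes an element of $(y,\hb)^{k_c}$. The
inserted monomial contributes a multiple of $\hb^{|b|}$. Walking along the knot,
we see that every label is at most $|a|+\sum_ck_c$. So only finitely many states
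contribute modulo a given power of $(y,\hb)$. This gives convergence and (a).
Termwise differentiation gives (c).

Moving a generator from one end of the trace to the other only reindexes the
state sum. For $j\ge2$, the generators $z_j,w_j$ commute with $\Pi$, which gives
$\tau(a\xi)=\tau(\phi(\xi)a)$. The identities $w_1\Pi=0$ and $\Pi z_1=0$ give
$\tau(aw_1)=0$ and $\tau(\phi(z_1)a)=0$. This is (b).

When $m=q^N$, neither a crossing nor $O_C$ takes a label $\ge N$ to a label $<N$
on the same strand. The last label is $0$, so only states with all labels $<N$
contribute. Their sum is the partial quantum trace over $V_N$, which gives (d).
\end{proof}

By (d), $\tau(1)$ is the series \eqref{eq.loop}.

\subsection{Holonomy}

Let $F_n=\langle x_1,\dots,x_n\rangle$ be the fundamental group of the slab
minus $K$, based at its left side. Then $\pi=F_n/(\ga=\beta(\ga))$ for the Artin
action of $\beta$, and $x_1=\mu$. A strand colored by $V_2$ that runs along
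$\ga\in F_n$ defines a $2\times2$ matrix $M(\ga)$ over $A(\cS)$. We compose paths
so that $M$ is a homomorphism. Explicitly,
$$
M(x_j)=(L^+_{j-1}\cdots L^+_1)^{-1}\,L_j^-L_j^+\,(L^+_{j-1}\cdots L^+_1).
$$

\begin{lemma}\label{lem.hol}
The following hold modulo $\hb$.
\begin{enumerate}
\item[(a)] $\phi(M(\ga))=M(\beta(\ga))$ entrywise. Also $O_C=\tr M(\ga)$ if $C$
is freely homotopic to $\ga$ in the slab.
\item[(b)] $M(x_j)$ has determinant $1$ and trace $m+m^{-1}$, and it equals
$\mathrm{diag}(m,m^{-1})$ at $z=w=0$.
\item[(c)] If $m^2-1$ is invertible, the off-diagonal entries of
$M(x_1),\dots,M(x_n)$ are formal coordinates at $z=w=0$. The upper entries have
charge $1$ and the lower entries have charge $-1$. The off-diagonal entries of
$M(x_1)$ are unit multiples of $z_1$ and $w_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The braid relations on $n+1$ strands give
$\hat\beta^{-1}M(\ga)\hat\beta=M(\beta(\ga))$. Conjugation by $\sk_j$ is trivial
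modulo $\hb$. Also, modulo $\hb$ all matrix entries commute and self-crossings
of $C$ have no effect, so $O_C$ is the trace of the holonomy. This is (a).

From \eqref{eq.L},
$$
L^-L^+\equiv\begin{pmatrix}\sk&\sk z\\ \se&\se z+\sk^{-1}\end{pmatrix},\qquad
\sk+\sk^{-1}+\se z\equiv m+m^{-1},
$$
which gives (b). The linear part of $\se$ is $2(m-m^{-1})w$. So the upper entry
of $M(x_j)$ has linear part a unit times $z_j$ plus a combination of
$z_1,\dots,z_{j-1}$. The lower entry has linear part a unit times $w_j$. This
gives (c).
\end{proof}

Let $\l(\xi)$ be the part of degree one of $\xi^--\xi^+$. It defines
endomorphisms of $Z$ and of $W$, and
\begin{equation}\label{eq.lin}
\xi^--\xi^+=\l(\xi)+(\text{terms of degree}\ge3).
\end{equation}

\begin{lemma}\label{lem.alex}
If $m^2-1$ is invertible in $\La$, the cokernels of $\l$ on $Z$ and on $W$ are
both isomorphic to $\fA\otimes_{\BC[t^{\pm1}]}\La$, where $t=m^2$.
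\end{lemma}

\begin{proof}
Let $\phi_1$ be the linear part of $\phi$. A linear map $f$ from $Z$ to a
$\La$-module $U$ kills $\l(Z)$ if and only if $f(\phi_1z_j)=f(z_j)$ for $j\ge2$
and $f(\phi_1z_1)=0$. The iterated coproduct of $F$ commutes with $\hat\beta$, so
$\phi_1$ fixes $\sum_jm^{1-j}z_j$. The conditions are therefore equivalent to
$f\circ\phi_1=f$ and $f(z_1)=0$.

Apply $f$ to the linear part of the upper entry of $M(\ga)$, and multiply by
$m^{\mathrm{lk}(\ga,K)}$. By Lemma \ref{lem.hol}, this identifies such maps $f$
with the crossed homomorphisms $\pi\to U$, twisted by $m^2$, that vanish on
$\mu$. These are the module maps $\fA\to U$.

For $W$, use the lower entries and the iterated coproduct of $\se$. This gives
$\fA$ with $t=m^{-2}$, which is isomorphic to $\fA$ with $t=m^2$ by Blanchfield
duality.
\end{proof}

\begin{lemma}\label{lem.rat}
Let $\cK$ be the fraction field of $\cS$. Then $\tau$ takes values in
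$\cK[[\hb]]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.trace}(a), $\tau$ extends linearly to a map
$A^0(\cK)\to\BC((y))[[\hb]]$ that kills $\cR(\cK)$. Since $\fA$ is a torsion
module, $\l$ is invertible over $\cK$.

A monomial of charge zero, other than a power of $\hb$, has the form $z_ja$.
Choose $\xi$ with $\l(\xi)=z_j$. By \eqref{eq.r} and \eqref{eq.lin}, $z_ja$
equals $r_\xi(a)-[a,\xi^-]$ up to terms of higher degree, and $[a,\xi^-]$ has
fewer letters $z,w$. Iterating gives $A^0(\cK)=\cR(\cK)+\cK[[\hb]]$. Finally,
$\tau(1)\in\cK[[\hb]]$ by \eqref{eq.loop}.
\end{proof}

\subsection{The kernel of the trace at a root}

Fix a cyclic root $m_0$ and put $m=m_0e^s$, so that $\pt=d/ds$. From now on we
write $A=A(\BC[[s]])$ and $\cR=\cR(\BC[[s]])$. By Lemma \ref{lem.rat} we can
expand the values of $\tau$ at $m_0$ and extend linearly. This gives
$$
\tau\colon A^0\big(\BC((s))\big)\to\BC((s))[[\hb]],
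$$
which still satisfies (a), (b) and (c) of Lemma \ref{lem.trace}. In particular,
$\tau$ maps elements of degree $\ge2j$ to multiples of $\hb^j$.

Let $\l_0$ be the value of $\l$ at $s=0$. By Lemma \ref{lem.alex} it has corank
one on both $Z$ and $W$. Let $\xi_0$ span its kernel in $Z$. Then
$\xi_0^-\ne0$: otherwise $\xi_0$ would be a multiple of $z_1$, whereas
$\l_0(z_1)\ne0$ because $\phi$ is an automorphism. So we can choose constant
linear forms
$$
\zeta\in Z\smallsetminus\l_0(Z),\qquad
\omega\in W\smallsetminus\l_0(W),\qquad\text{with}\quad[\omega,\xi_0^-]=\hb .
$$

We use a second filtration of $A$, by {\em weight}:
$$
\mathrm{wt}(s)=\mathrm{wt}(z_j)=\mathrm{wt}(w_j)=2,\qquad\mathrm{wt}(\hb)=5 .
$$
Each $A^d$ is complete for it, and the associated graded algebra is the
commutative ring $\BC[s,\hb,z,w]$. The {\em leading form} of an element is its
part of lowest weight. Let $I$ be the ideal of this ring generated by
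$\l_0(Z)$ and $\l_0(W)$. The quotient by $I$ is $\BC[s,\hb,\zeta,\omega]$.

The next lemma says that the relations $\cR$ allow us to eliminate $\hb$.

\begin{lemma}\label{lem.span}
For $j\ge0$, let $\theta_j\in A^0$ have a leading form of weight $4j$ that is
congruent modulo $I$ to a nonzero multiple of $(\zeta\omega)^j$. Then every
$b\in A^0$ can be written as
$$
b=r+\sum_{j\ge0}f_j(s)\,\theta_j,\qquad r\in\cR,\quad f_j\in\BC[[s]].
$$
\end{lemma}

\begin{proof}
Let $\xi$ be a constant linear form in $Z$ or $W$, and let $a$ be homogeneous of
weight $k$. By \eqref{eq.lin}, $\xi^--\xi^+$ equals $\l_0(\xi)$ up to terms of
weight $\ge4$. The commutator $[a,\xi^-]$ has weight $\ge k+3$. So \eqref{eq.r}
gives two kinds of leading forms.
\begin{itemize}
\item If $\l_0(\xi)\ne0$, the leading form of $r_\xi(a)$ is $\l_0(\xi)a$, of
weight $k+2$. These span the part of $I$ of charge zero.
\item If $\xi=\xi_0$, then $r_\xi(a)=[a,\xi_0^-]$ up to terms of weight
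$\ge k+4$. For $a=s^i\hb^r\zeta^j\omega^{j+1}$, the leading form is
$(j+1)\,s^i\hb^{r+1}(\zeta\omega)^j$.
\end{itemize}
Together with the leading forms of the $s^i\theta_j$, these span the part of
$\BC[s,\hb,z,w]$ of charge zero. So we can cancel the leading form of $b$ and
repeat. The weights of the elements $a$ and $s^i\theta_j$ that are used tend to
infinity, so the process converges.
\end{proof}

\begin{proposition}\label{prop.ker}
If $b\in A^0$ and $\tau(b)=0$, then $b\in\cR$.
\end{proposition}

\begin{proof}
Take $\theta_j=\zeta^j\omega^j$. We first find the lowest term of
$\tau(\theta_j)$. Over $\BC((s))$ there is a unique $\xi\in Z$ with
$\l(\xi)=\zeta$. Write $[\omega,\xi^-]=\kappa(s)\hb$. Since
$\zeta\notin\l_0(Z)$, the vector $\xi$ has a pole at $s=0$. Its leading Laurent
coefficient lies in $\ker\l_0=\BC\xi_0$. So $\kappa$ has a pole too, and in
particular $\kappa\neq0$.

By \eqref{eq.r} and \eqref{eq.lin},
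$$
r_\xi(\zeta^{j-1}\omega^j)=\theta_j+j\kappa\hb\,\theta_{j-1}
+(\text{terms of degree}\ge2j+2).
$$
Applying $\tau$ and using induction on $j$, we get
$$
\tau(\theta_j)=j!\,(-\kappa)^jQ_0\,\hb^j+O(\hb^{j+1}).
$$

Now write $b=r+\sum_jf_j\theta_j$ by Lemma \ref{lem.span}. Then
$\sum_jf_j\,\tau(\theta_j)=0$. If $j$ were the least index with $f_j\ne0$, the
coefficient of $\hb^j$ in this sum would be nonzero. So all $f_j$ vanish, and
$b=r$.
\end{proof}

We now pass to representations. Let $R_K$ be the variety of pairs $(m,\rho)$,
where $m\ne0,\pm1$ and $\rho\colon\pi\to\SL_2(\BC)$ satisfies
$\rho(\mu)=\mathrm{diag}(m,m^{-1})$. Then $X_K$ is the quotient of $R_K$ by the
diagonal torus. The closed orbit over $\chi_{m_0}$ is the diagonal
representation $\rho_0$. Let $\cO$ be the completed local ring of $R_K$ at
$\rho_0$. Its torus-invariant part is the completed local ring of $X_K$ at
$\chi_{m_0}$.

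\begin{lemma}\label{lem.eps}
There is a continuous $\BC[[s]]$-algebra map $\e\colon A\to\cO$ that kills $\hb$
and $\cR$, maps $A^0$ onto the torus-invariant part of $\cO$, and satisfies
$\e(H)=\log l$.
\end{lemma}

\begin{proof}
The matrices $\rho(x_j)\in\SL_2(\cO)$ have trace $m+m^{-1}$ and reduce to
$\mathrm{diag}(m_0,m_0^{-1})$. Such a matrix is determined by its off-diagonal
entries. So by Lemma \ref{lem.hol}(b),(c) there is a unique continuous map $\e$
with $\e(\hb)=0$ and $\e(M(\ga))=\rho(\ga)$. The entries of the $\rho(x_j)$
generate $\cO$ topologically over $\BC[[s]]$, and the torus acts according to
charge. So $\e(A^0)$ is the invariant part of $\cO$.

Since $\rho\circ\beta=\rho$, Lemma \ref{lem.hol}(a) gives $\e\circ\phi=\e$.
Since $\rho(x_1)$ is diagonal, $\e(z_1)=\e(w_1)=0$. Hence $\e(\xi^--\xi^+)=0$
for every generator $\xi$, and $\e(\cR)=0$ by \eqref{eq.r}.

It remains to compute $\e(H)$. The operator $\nabla$ raises the degree by $2$, so
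$e^{\pm\nabla}$ is defined. By Lemma \ref{lem.trace}(c),
\begin{equation}\label{eq.shift}
\tau(e^{\pm\nabla}a)=\tau(a)\big|_{m\mapsto q^{\pm1}m},\qquad
e^{\pm\nabla}a\equiv e^{\pm H}a\pmod\hb .
\end{equation}
Put $v=m-m^{-1}$, so that $\tau(v)$ specializes to $(q-q^{-1})J_N$.

For $j=0,1$, let $C_j$ be the $0$-framed parallel of $K$ in the class
$\ell\mu^j$. We have $V_N\otimes V_2=V_{N+1}\oplus V_{N-1}$, and a full twist of
the two strands acts on the summands by $q^{N-1}$ and $q^{-N-1}$. So the
invariant of $K\cup C_j$ is
$$
q^{j(N-1)}J_{N+1}+q^{-j(N+1)}J_{N-1}.
$$
A power series in $y$ and $\hb$ that vanishes at $y=N\hb$ for all large $N$ is
zero. Hence, by Lemma \ref{lem.trace}(d), the element
$$
(m/q)^je^{\nabla}v+(mq)^{-j}e^{-\nabla}v-v\,O_{C_j}\in A^0(\cS)
$$
has trace zero. By Proposition \ref{prop.ker} it lies in $\cR$, so $\e$ kills
it. Put $l'=e^{\e(H)}$. As $v$ is a unit, Lemma \ref{lem.hol}(a) gives
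$$
m^jl'+(m^jl')^{-1}=\tr\rho(\ell\mu^j)=m^jl+(m^jl)^{-1}\qquad(j=0,1).
$$
Since $m^2-1$ is a unit, these two equations imply $l'=l$. Both $\e(H)$ and
$\log l$ lie in the maximal ideal of $\cO$, so they are equal.
\end{proof}

\subsection{Proofs of the results}

\begin{proof}[Proof of Theorem \ref{thm.1}]
Let $P=\sum_jp_j\,l^j$ be a recurrence, and put
$$
b=\sum_jp_j(q,m)\,e^{j\nabla}(m-m^{-1})\in A^0(\cS).
$$
By \eqref{eq.shift}, $\tau(b)$ vanishes at $y=N\hb$ for all large $N$, so
$\tau(b)=0$. Proposition \ref{prop.ker} gives $b\in\cR$. By Lemma \ref{lem.eps},
$$
0=\e(b)=(m-m^{-1})\,P(1,m,l)\quad\text{in }\cO .
$$
So $P(1,m,l)$ vanishes in the completed local ring of $X_K$ at $\chi_{m_0}$. By
Krull's intersection theorem it vanishes in the local ring, and so on every
component through that point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.1}]
Let the determinant of $K$ be $p$. L\^e proved, for every two-bridge knot, that
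each factor of the classical limit of the minimal recurrence that involves $l$
divides the $A$-polynomial \cite[Theorem 1]{Le}. We prove the converse.

By Riley \cite{Ri} and Burde \cite{Bu}, the nonabelian part of $X_K$ is a plane
curve $\Phi(m^2,u)=0$. Here $\Phi\in\BZ[t^{\pm1},u]$ is monic in $u$, and the
line $u=0$ consists of the characters $\chi_m$. Up to units,
$$
\Phi(t,0)=\D(t),\qquad
\Phi(-1,u)=\prod_{j=1}^{(p-1)/2}\big(u+4\sin^2(\pi j/p)\big).
$$
Let $\Psi$ be an irreducible factor of $\Phi(m^2,u)$ in $\BZ[m^{\pm1},u]$. It is
monic in $u$ up to a unit, and has positive degree in $u$. Since $p$ is a prime
power, none of the algebraic integers $4\sin^2(\pi j/p)$ is a unit. So
$\Psi(\sqrt{-1},0)$ is not a unit.

On the other hand, $\Psi(m,0)$ divides $\D(m^2)$, so $\Psi(1,0)=\pm1$. It follows
that $\Psi(m,0)$ is not a monomial, and so it vanishes at some root $m_0$. This
root is cyclic. By Theorem \ref{thm.1}, $P(1,m,l)$ vanishes on the abelian
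component and on a complex component of $\Psi=0$. As $P$ has rational
coefficients, it vanishes on the Galois conjugates of that component as well.
Thus it vanishes on all of $X_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.2}]
We first claim that the part of $H$ of weight $4$ is a nonzero multiple of
$\zeta\omega$ modulo $I$. Work over $\BC[[s]]$. Since the root is simple,
Lemma \ref{lem.alex} gives
$$
Z=\l(Z)+\BC[[s]]\zeta,\qquad W=\l(W)+\BC[[s]]\omega,\qquad s\zeta\in\l(Z).
$$
Let $B$ be the $\BC[[s]]$-span of $\hb$ and of the products $\l(\xi)\eta$, where
one of $\xi,\eta$ lies in $Z$ and the other in $W$. The relation
$\tau(r_\xi(\eta))=0$ shows that
$$
\tau(B)\subset\hb\,Q_0\,\BC[[s]]+O(\hb^2).
$$
The part of $H$ of degree $2$ lies in $B+c\,\zeta\omega$ for some constant $c$.
If $c$ were zero, the coefficient of $\hb$ in $\tau(H)$ would lie in
$Q_0\,\BC[[s]]$. But $\tau(H)=\hb\,\pt\tau(1)$, so this coefficient is
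$\pt Q_0$, and $\pt Q_0/Q_0$ has a pole. So $c\neq0$, which proves the claim.

Put $\theta_j=\nabla^j1$. It has degree $\ge2j$, and it is congruent to $H^j$
modulo $\hb$. The weight of a monomial is at least twice its degree, with
equality only if it involves neither $s$ nor $\hb$. So $\theta_j$ has a leading
form of weight $4j$, congruent to $(c\,\zeta\omega)^j$ modulo $I$. Thus
Lemma \ref{lem.span} applies to these $\theta_j$, and in particular
\begin{equation}\label{eq.hbar}
\hb=r+\sum_{j\ge0}f_j(s)\,\nabla^j1,\qquad r\in\cR,\quad f_j\in\BC[[s]].
\end{equation}
Applying $\tau$ gives
$$
\hb\sum_k\hb^kQ_k=\sum_{j\ge0}f_j\,(\hb\,\pt)^j\sum_k\hb^kQ_k .
$$
Comparing powers of $\hb$, we find that $f_0=0$ and that $f_1,f_2,\dots$ solve
\eqref{eq.g}. So $g_j=f_j$ is regular at $m_0$. Also $g_1=Q_0/\pt Q_0$ has a
simple zero there.

Put $x=\log l$. By Lemmas \ref{lem.span} and \ref{lem.eps}, the completed local
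ring of $X_K$ at $\chi_{m_0}$ is a quotient of $\BC[[s,x]]$. Applying $\e$ to
\eqref{eq.hbar} shows that it is a quotient of
$$
\BC[[s,x]]\big/\big(x\,(g_1+g_2x+g_3x^2+\cdots)\big).
$$
This is the ring of a reduced curve with exactly two branches. The germ of $X_K$
has at least two branches: the abelian one, and the curve of irreducible
characters that Heusener, Porti and Su\'arez construct at every simple root
\cite{HPS}. So the two rings are equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.2}]
We use the following facts about the volume $\Vol$ of representations of a
hyperbolic knot group \cite[Section 4.5]{CCGLS}, \cite{Du,Fr}.
\begin{itemize}
\item On a curve of characters, $\Vol$ is continuous, and $d\Vol$ is a universal
constant times $\log|l|\,d\arg m-\log|m|\,d\arg l$.
\item $\Vol$ vanishes at reducible characters.
\item $|\Vol|\le\vol(K)$, with equality at discrete faithful characters.
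\end{itemize}

Let $Y\subset X_K$ be a canonical component that contains $\chi_{m_0}$, where
$m_0$ is simple. The knots $K$ and $K'$ have the same $Q_k$. So $m_0$ is a simple
root of $K'$, and the functions $g_j$ agree. By Theorem \ref{thm.2} there is a
curve $Y'\subset X_{K'}$ such that $(m,l)$ maps the germs of $Y$ and $Y'$ at
their reducible points isomorphically onto the same smooth branch.

Consider the fiber product of $Y$ and $Y'$ over $(\BC^*)^2$. Let $\widetilde Y$
be the normalization of its component through this common germ. The two volume
functions pull back to the connected curve $\widetilde Y$. There they have the
same differential, and both vanish over the reducible point. So they are equal.
The image of $\widetilde Y$ in $Y$ omits only finitely many points. Therefore
$$
\vol(K)=\sup_Y|\Vol|\le\sup_{Y'}|\Vol|\le\vol(K').
$$

If $K'\in\cC$ too, then by symmetry the volumes are equal. By J\o rgensen and
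Thurston, only finitely many hyperbolic $3$-manifolds have a given volume
\cite{Th}, and knots are determined by their complements \cite{GoL}. The last
assertion follows because the Kontsevich integral determines every $J_N$.
\end{proof}

\begin{thebibliography}{CCGLS}

\bibitem[BG]{BG} D. Bar-Natan and S. Garoufalidis,
{\em On the Melvin--Morton--Rozansky conjecture},
Invent. Math. 125 (1996) 103--133.

\bibitem[Bu]{Bu} G. Burde,
{\em $SU(2)$-representation spaces for two-bridge knot groups},
Math. Ann. 288 (1990) 103--119.

\bibitem[CCGLS]{CCGLS} D. Cooper, M. Culler, H. Gillet, D. Long and P. Shalen,
{\em Plane curves associated to character varieties of 3-manifolds},
Invent. Math. 118 (1994) 47--84.

\bibitem[DG]{DG} R. Detcherry and S. Garoufalidis,
{\em A diagrammatic approach to the AJ Conjecture},
Math. Ann. 378 (2020) 447--484.

\bibitem[Du]{Du} N. Dunfield,
{\em Cyclic surgery, degrees of maps of character curves, and volume rigidity
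for hyperbolic manifolds}, Invent. Math. 136 (1999) 623--657.

\bibitem[Fr]{Fr} S. Francaviglia,
{\em Hyperbolic volume of representations of fundamental groups of cusped
3-manifolds}, Int. Math. Res. Not. (2004) 425--459.

\bibitem[FGL]{FGL} C. Frohman, R. Gelca and W. Lofaro,
{\em The A-polynomial from the noncommutative viewpoint},
Trans. Amer. Math. Soc. 354 (2002) 735--747.

\bibitem[Ga1]{Ga1} S. Garoufalidis,
{\em Whitehead doubling persists},
Algebr. Geom. Topol. 4 (2004) 935--942.

\bibitem[Ga2]{Ga2} S. Garoufalidis,
{\em On the characteristic and deformation varieties of a knot},
Geom. Topol. Monogr. 7 (2004) 291--309.

\bibitem[GGMW]{GGMW} S. Garoufalidis, J. Gu, M. Mari\~no and C. Wheeler,
{\em Resurgence of Chern--Simons theory at the trivial flat connection},
arXiv:2111.04763.

\bibitem[GK]{GK} S. Garoufalidis and A. Kricker,
{\em A rational noncommutative invariant of boundary links},
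Geom. Topol. 8 (2004) 115--204.

\bibitem[GL]{GL} S. Garoufalidis and T. T. Q. L\^e,
{\em The colored Jones function is $q$-holonomic},
Geom. Topol. 9 (2005) 1253--1293.

\bibitem[GoL]{GoL} C. Gordon and J. Luecke,
{\em Knots are determined by their complements},
J. Amer. Math. Soc. 2 (1989) 371--415.

\bibitem[Gu]{Gu} S. Gukov,
{\em Three-dimensional quantum gravity, Chern--Simons theory, and the
A-polynomial}, Comm. Math. Phys. 255 (2005) 577--627.

\bibitem[GMP]{GMP} S. Gukov, M. Mari\~no and P. Putrov,
{\em Resurgence in complex Chern--Simons theory}, arXiv:1605.07615.

\bibitem[HPS]{HPS} M. Heusener, J. Porti and E. Su\'arez Peir\'o,
{\em Deformations of reducible representations of 3-manifold groups into
$\SL_2(\BC)$}, J. Reine Angew. Math. 530 (2001) 191--227.

\bibitem[HL]{HL} V. Huynh and T. T. Q. L\^e,
{\em On the colored Jones polynomial and the Kashaev invariant},
J. Math. Sci. 146 (2007) 5490--5504.

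\bibitem[KR]{KR} R. Kashaev and N. Reshetikhin,
{\em Invariants of tangles with flat connections in their complements},
Proc. Sympos. Pure Math. 73 (2005) 151--172.

\bibitem[Le]{Le} T. T. Q. L\^e,
{\em The colored Jones polynomial and the A-polynomial of knots},
Adv. Math. 207 (2006) 782--804.

\bibitem[LT]{LT} T. T. Q. L\^e and A. Tran,
{\em On the AJ conjecture for knots},
Indiana Univ. Math. J. 64 (2015) 1103--1151.

\bibitem[LZ]{LZ} T. T. Q. L\^e and X. Zhang,
{\em Character varieties, A-polynomials and the AJ conjecture},
Algebr. Geom. Topol. 17 (2017) 157--188.

\bibitem[Ri]{Ri} R. Riley,
{\em Nonabelian representations of 2-bridge knot groups},
Quart. J. Math. Oxford 35 (1984) 191--208.

\bibitem[Ro]{Ro} L. Rozansky,
{\em The universal $R$-matrix, Burau representation, and the Melvin--Morton
expansion of the colored Jones polynomial}, Adv. Math. 134 (1998) 1--31.

\bibitem[Th]{Th} W. Thurston,
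{\em The geometry and topology of three-manifolds},
Princeton lecture notes (1979).

\end{thebibliography}

\end{document}
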